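\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\numberwithin{equation}{section}

\begin{document}
\title{Universality of the Duits-Geudens critical kernel}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Duits-Geudens kernel is built out of the tacnode Riemann-Hilbert problem. It was found in the two-matrix model with one quadratic and one even quartic potential.

We introduce an asymmetric version of this kernel and prove that the resulting family is universal. For arbitrary confining polynomial potentials, it is the double scaling limit at every interior point where the limiting eigenvalue density vanishes like a square root. No assumption is made on symmetry, on the number of intervals, or on the rest of the spectrum. We also show that the Duits-Geudens kernel occurs for potentials of all even degrees, apart from the Gaussian case.
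\end{abstract}

\section{Introduction}

The tacnode Riemann-Hilbert (RH) problem of \cite{DKZ} gives rise to two correlation kernels. One describes two groups of non-intersecting Brownian motions that touch. The other was discovered by Duits and Geudens \cite{DG} in the Hermitian two-matrix model
\begin{equation} \label{model}
\frac{1}{Z_n} \exp\left(-n \Tr (V(M_1)+W(M_2)-M_1M_2)\right) dM_1\, dM_2,
\end{equation}
with $V$ quadratic and $W$ an even quartic. For a special choice of the coefficients, the limiting eigenvalue density of $M_1$ vanishes like a square root at an interior point of its support. This cannot happen in a one-matrix model with a polynomial potential.

The kernel itself is well understood. Kuijlaars \cite{K} expressed it in terms of Airy resolvents, and Liechty and Wang \cite{LW} wrote it as a double integral of Painlev\'e II $\psi$-functions. However, to our knowledge the example of \cite{DG} is the only ensemble in which it has been obtained. The proof rests on a global steepest descent analysis, which was developed for even potentials with $W$ quartic \cite{DK,DKM,Mo}.

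In this paper we prove universality. We allow arbitrary confining polynomials $V$ and $W$, and we find the double scaling limit at every interior square root zero of the density. It is the Duits-Geudens kernel if the square root has the same coefficient on both sides. In general it is a one-parameter deformation of that kernel, which appears to be new.

The results are stated in section \ref{sec:statement}, and the main one is Theorem \ref{main}. Its proof in section \ref{sec:proofs} uses no global steepest descent analysis. The biorthogonal polynomials satisfy two differential systems that are Laplace transforms of each other \cite{BEH}. Four exponents coalesce in the system for $M_1$, but only two in the system for $M_2$. The key step is Proposition \ref{normalform}, which reduces the latter, with an exponentially small error, to the Lax system of the Hastings-McLeod solution. A local Laplace transform then takes us back to $M_1$. Section \ref{sec:complements} deals with the limiting kernel and its parameters, and one computation is postponed to section \ref{sec:appendix}.

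Several ideas come from earlier work. Local normal forms at turning points go back to Sibuya \cite{Sib}, and Bleher and Its \cite{BI} combined differential systems with Painlev\'e II in the one-matrix model, see also \cite{CK}. The integral transform that relates the two limiting Lax systems is due to Liechty and Wang \cite{LW}.

\section{Statement of results} \label{sec:statement}

\subsection{The two-matrix model}

Let $V$ and $W$ be real polynomials of even degrees $d_1+1$ and $d_2+1$ with positive leading coefficients, not both quadratic. We consider \eqref{model} with $V,W$ replaced by real polynomials $V_n \to V$, $W_n \to W$ of the same degrees. A non-zero coupling constant in front of $M_1M_2$ can be absorbed in $M_2$.

The monic biorthogonal polynomials $p_k$, $q_k$ are defined by
\[ \iint p_j(x) q_k(y) e^{-n(V_n(x)+W_n(y)-xy)} dx\,dy = h_k \delta_{jk}, \qquad h_k>0. \]
Their zeros are real and simple \cite{ErM}, and the zeros of consecutive polynomials interlace \cite{DGK}. We put
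\begin{align*}
f_k &= h_k^{-1/2} p_k e^{-nV_n}, & \widehat f_k(y) &= \int f_k(x) e^{nxy}dx, \\
g_k &= h_k^{-1/2} q_k e^{-nW_n}, & \widehat g_k(x) &= \int g_k(y) e^{nxy}dy.
\end{align*}
The eigenvalues of $M_1$ form a determinantal point process \cite{EyM} with kernel
\[ K_n(x,x') = \sum_{k=0}^{n-1} f_k(x) \widehat g_k(x'). \]

\subsection{The spectral curve}

The empirical eigenvalue measures of $M_1$ and $M_2$ converge to compactly supported measures $\mu_1$ and $\mu_2$, see \cite{G} and Lemma \ref{apriori}. Let
\[ S_j(z) = \int \frac{d\mu_j(\lambda)}{z-\lambda}, \qquad Y = V'-S_1, \qquad X = W'-S_2. \]
On the real line we take boundary values from above. The spectral curve for finite $n$ is the zero set of the polynomial
\begin{multline} \label{En}
E_n(x,y) = (V_n'(x)-y)(W_n'(y)-x)+1 \\ - \frac1n \mathbb E \Tr \left[ \frac{V_n'(x)-V_n'(M_1)}{x-M_1} \, \frac{W_n'(y)-W_n'(M_2)}{y-M_2} \right].
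\end{multline}
The next result is the rigorous form of a well-known computation with loop equations \cite{Ey}.

\begin{proposition} \label{curve}
The polynomials $E_n$ converge to an irreducible polynomial $E$ that depends only on $V$ and $W$, and $E(x,Y(x)) = E(X(y),y)=0$.
\end{proposition}

The leading coefficients of $E$ in $x$ and in $y$ are constants. Thus $X$ and $Y$ are locally bounded algebraic functions, and $\mu_1$ has the continuous density $\rho_1 = \pi^{-1}\Im Y$. We call $x^*$ a \emph{square root point} if
\begin{equation} \label{sqrt}
\rho_1(x) \sim c_\pm |x-x^*|^{1/2} \qquad \text{as } x \to x^*\pm,
\end{equation}
with $c_+,c_->0$. We then put
\[ y^* = Y(x^*), \qquad \kappa = \frac{2c_+c_-}{\pi^2(c_+^2+c_-^2)^2}, \qquad \beta = \frac{c_-^2-c_+^2}{2c_+c_-}. \]

\begin{proposition} \label{tacnode}
Let $x^*$ be a square root point. Near $(x^*,y^*)$ the polynomial $E$ equals $(x-X_+(y))(x-X_-(y))$ times a non-vanishing analytic function, where $X_\pm$ are analytic and
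\[ X_\pm(y) = x^* + \kappa(\beta \pm i)(y-y^*)^2 + O((y-y^*)^3). \]
Moreover $X = X_+$ near $y^*$ in the upper half-plane.
\end{proposition}

By Weierstrass preparation, $E_n$ is then near $(x^*,y^*)$ a non-vanishing multiple of
\begin{equation} \label{TD}
(x-T_n(y))^2 + D_n(y),
\end{equation}
with real analytic $T_n \to \frac12(X_++X_-)$ and $D_n \to -\frac14(X_+-X_-)^2$. Let $y_{n,1},\ldots,y_{n,4}$ be the zeros of $D_n$ near $y^*$, and let $y_n$ be their mean. Put
\[ x_n = T_n(y_n), \qquad \kappa_n = \left(D_n^{(4)}(y_n)/24\right)^{1/2}, \qquad \varepsilon_n = \left(\frac{4}{\kappa_n n}\right)^{1/3}. \]
Then $x_n \to x^*$, $y_n \to y^*$ and $\kappa_n \to \kappa$. The double scaling variables are
\begin{equation} \label{sntn}
s_n = -\varepsilon_n^{-2} \sum_{j=1}^4 (y_{n,j}-y_n)^2, \qquad t_n = n\varepsilon_n^2\, T_n'(y_n).
\end{equation}

\subsection{The limiting kernel}

Let $q=q(s)$ be the Hastings-McLeod solution of $q''=sq+2q^3$. It has no real poles, and $q = O(1+|s|^{1/2})$, $q' = O(1+|s|)$ on the real line \cite{HM}. With $\sigma_1,\sigma_3$ the Pauli matrices, its Lax pair is
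\begin{equation} \label{FN}
\begin{aligned}
\frac{\partial \psi}{\partial z} &= \begin{pmatrix} -i(4z^2+s+2q^2) & 4zq+2iq' \\ 4zq-2iq' & i(4z^2+s+2q^2) \end{pmatrix}\psi, \\
\frac{\partial \psi}{\partial s} &= (-iz\sigma_3+q\sigma_1)\psi.
\end{aligned}
\end{equation}
Let $\psi^{(1)},\psi^{(2)}$ be the entire solutions such that
\[ \begin{pmatrix} \psi^{(1)} & \psi^{(2)} \end{pmatrix} = (I+O(1/z)) e^{-i(\frac43 z^3+sz)\sigma_3} \qquad \text{as } z \to \pm\infty, \]
and let $\psi^{(0)} = \psi^{(1)}+\psi^{(2)}$. We take the following facts from the RH problem for these functions, see \cite[section 2.6]{K}. We have $\det(\psi^{(0)},\psi^{(2)})=1$ and
\[ \psi^{(1)}(z) = \sigma_1 \overline{\psi^{(2)}(\bar z)} = \sigma_1\psi^{(2)}(-z). \]
For $\Im z \geq 0$ and bounded real $s$,
\begin{equation} \label{psibound}
|\psi^{(0)}(z)| \leq Ce^{C|z|} |e^{-4iz^3/3}|, \qquad |\psi^{(2)}(z)| \leq Ce^{C|z|} |e^{4iz^3/3}|.
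\end{equation}

Write $\beta = \cot \omega$ with $0<\omega<\pi$. Let $\Sigma$ run along rays from $\infty e^{i(\omega+2\pi)/3}$ to $0$ and on to $\infty e^{i\omega/3}$. Put
\[ \theta(z) = \tfrac43\beta z^3+\tfrac12 tz^2, \qquad k(z,w) = e^{\theta(z)-\theta(w)} \det\left(\psi^{(0)}(z),\psi^{(2)}(w)\right), \]
and for real $\xi,\eta$ define
\begin{equation} \label{kernel}
\mathbb K(\xi,\eta;s,t,\beta) = \frac{1}{2\pi^2} \Re \int_{-i\infty}^{i\infty} dz \int_\Sigma dw \; e^{\eta w-\xi z}\, \frac{k(z,w)}{z-w}.
\end{equation}
The integral converges absolutely by \eqref{psibound}. For $\beta=0$ it is the Duits-Geudens kernel $K^{crit}$, normalized as in \cite[section 4.2]{K}. The following formula is a version of a result of \cite{LW}.

\begin{proposition} \label{DG}
With $s = 2^{2/3}(2\sigma-\tau^2)$ and $t=-2^{7/3}\tau$ we have
\[ K^{crit}(x,y;\sigma,\tau) = 2^{2/3}\, \mathbb K(-2^{2/3}x,-2^{2/3}y;s,t,0). \]
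\end{proposition}

\subsection{Universality}

We can now state the main theorem.

\begin{theorem} \label{main}
Let $x^*$ be a square root point, and suppose that $s_n \to s \in \mathbb R$ and $t_n \to t \in \mathbb R$. Then
\begin{equation} \label{limit}
\lim_{n\to\infty} \frac{e^{y_n(\xi-\eta)/\varepsilon_n}}{n\varepsilon_n} K_n\left(x_n+\frac{\xi}{n\varepsilon_n},\, x_n+\frac{\eta}{n\varepsilon_n}\right) = \mathbb K(\xi,\eta;s,t,\beta),
\end{equation}
uniformly for $\xi,\eta$ in compact subsets of $\mathbb R$.
\end{theorem}

The exponential prefactor drops out of all correlation functions.

\begin{remark}
Suppose that the equilibrium density of a polynomial $V_0$ vanishes quadratically at an interior point $y^*$. Take $V = x^2/(2\tau)$ and $W = V_0+\tau y^2/2$. Then $M_2$ is the one-matrix model with potential $V_0$, and $M_1$ is $\tau M_2$ plus an independent GUE matrix of variance $\tau$. At the critical value $\tau = \int (y-y^*)^{-2}d\mu_2(y)$ there is a square root point, in general with $c_+ \neq c_-$ \cite{CKLW}. The local limit was found in \cite{CKLW} for subcritical perturbations. Theorem \ref{main} treats the critical ones.
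\end{remark}

\subsection{The parameters $s$ and $t$}

The variables \eqref{sntn} depend on finitely many moments of the model. We do not determine their asymptotics in terms of $V_n$ and $W_n$ in full generality, but we give two results about them. The first shows that square root points, and all values of $s$ and $t$, occur in every degree.

\begin{theorem} \label{existence}
Let $V^\circ$, $W^\circ$ be even polynomials with positive leading coefficients. Let $\delta \geq 0$ be sufficiently small, and consider the potentials
\[ \frac{x^2}{2\tau}+\delta V^\circ(x), \qquad \frac{y^4}{4}+\frac{\alpha y^2}{2}+\delta W^\circ(y). \]
For all $s,t \in \mathbb R$ there are $(\alpha,\tau) = (\alpha_n,\tau_n)$ near $(-1,1)$ for which \eqref{limit} holds with $x_n=y_n=\beta=0$. At each accumulation point of $(\alpha_n,\tau_n)$ the origin is a square root point.
\end{theorem}

The model of \cite{DG} is the case $\delta=0$.

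The second result is about curves of genus zero. We call an ordinary node of $E=0$ \emph{visible} if it has the form $(x_0,Y(x_0))$, where some neighborhood of $x_0$ contains a bounded number of zeros of $p_n$, or the form $(X(y_0),y_0)$ with the same condition on $q_n$. The condition on the zeros is automatic if $x_0$, respectively $y_0$, is not real.

\begin{proposition} \label{rate}
Let $x^*$ be a square root point. Suppose that $E=0$ has genus zero, and that its singular points in $\mathbb C^2$ other than $(x^*,y^*)$ are visible nodes. Then
\[ \|E_n-E\| = O\left(n^{-1}+\|V_n-V\|+\|W_n-W\|\right). \]
In particular, if $V_n=V$ and $W_n=W$, then \eqref{limit} holds with $s=t=0$ and with $x^*,y^*,\kappa$ in place of $x_n,y_n,\kappa_n$.
\end{proposition}

\section{Proofs of Propositions \ref{curve}, \ref{tacnode} and Theorem \ref{main}} \label{sec:proofs}

We write $\hbar=1/n$. For a function $F$ we put $F^*(z) = \overline{F(\bar z)}$, and we call $F$ real if $F^*=F$. We pass to subsequences freely, since the limits that we claim do not depend on them. Every statement in sections \ref{sec:apriori}, \ref{sec:systems} and \ref{sec:second} has a counterpart with the two matrices interchanged.

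\subsection{A priori estimates} \label{sec:apriori}

Let $U(z) = \int \log|z-\lambda|\,d\mu_1(\lambda)$, and let $F_\delta(x)$ denote the mean of $F$ over $[x-\delta,x+\delta]$.

\begin{lemma} \label{apriori}
Fix $k-n$, and take $k \times k$ matrices in \eqref{model}. There are $c,R>0$ and measures $\mu_1,\mu_2$, the latter depending only on $V,W$, such that the following hold for large $n$.
\begin{enumerate}
\item[(a)] $\mathbb P(\|M_1\|+\|M_2\|>L) \leq e^{-cnL^2}$ for $L \geq R$.
\item[(b)] The empirical measures lie outside a given neighborhood of $(\mu_1,\mu_2)$ with probability $O(e^{-Cn})$, for every $C$.
\item[(c)] The zeros of $p_k$ are bounded and have limiting distribution $\mu_1$.
\item[(d)] For non-real $z$, $x = \Re z$ and $\delta>0$,
\[ \limsup_{n \to \infty} \tfrac1n \log|f_k(z)\widehat g_k(z)| \leq 2U(z)-2U_\delta(x)+V_\delta(x)-\Re V(z). \]
\end{enumerate}
\end{lemma}

\begin{proof}
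Condition on $M_2$, on the eigenvectors of $M_1$, and on all but the first of its unordered eigenvalues $\lambda_i$. The density of $\lambda_1$ is
\[ \varpi(x) = N^{-1} e^{-nV_n(x)+nbx} \prod_{i \geq 2}(x-\lambda_i)^2, \qquad b \in \mathbb R, \quad |b| \leq \|M_2\|. \]
With $\ell = \log|\cdot|$, Jensen's inequality gives for every real $x$
\begin{equation} \label{jensen}
N \geq 2\delta \exp\Big(2\sum_{i\geq2} \ell_\delta(x-\lambda_i) - n(V_n)_\delta(x)+nbx\Big).
\end{equation}

(a) Taking $x=0$ and $\delta=1$ in \eqref{jensen}, we get
\[ \varpi(x) \leq C^n(1+|x|)^{2k}e^{-nV_n(x)+nbx}, \]
and similarly for $M_2$. We may assume $\deg W \geq 4$. Choose $\Lambda$ so large that $V(x)-x^2/\Lambda$ has a positive leading coefficient and degree at least two. On the event $|\lambda_1| \geq \Lambda\|M_2\|$ we have $b\lambda_1 \leq \lambda_1^2/\Lambda$, so the bound is at most $e^{-cn\lambda_1^2}$ for large $|\lambda_1|$. An eigenvalue of $M_2$ of modulus at least $\|M_1\|/\Lambda$ is treated in the same way, using $W(y)-\Lambda y^2$. A union bound gives (a).

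(b) Restrict both spectra to $[-L,L]$. By \cite{GZ} the empirical measures satisfy a large deviation principle with speed $n^2$. The rate function is strictly convex \cite[Property 2.2 and Theorem 3.3]{G}; the growth condition in \cite{G} plays no role on a compact interval. So there is a unique minimizer, which by (a) does not depend on $L \geq R$. Now take $L$ large.

(c) We have $p_k(x) = \mathbb E\det(x-M_1)$. For real $x$ of large modulus, the event $\|M_1\|>|x|/2$ contributes at most $1$ by (a). Hence $p_k(x) \neq 0$ there, and $\frac1n\log|p_k(x)| \to U(x)$ by (b). Since the zeros are real, (c) follows.

(d) The one-point function $\sum_{j<k}f_j\widehat g_j$ equals $k\,\mathbb E\varpi$. By \eqref{jensen}, in which $b$ cancels,
\[ |\varpi(z)| \leq \frac{1}{2\delta}\exp\Big(2\sum_{i \geq 2}\big(\ell(z-\lambda_i)-\ell_\delta(x-\lambda_i)\big) + n(V_n)_\delta(x)-n\Re V_n(z)\Big). \]
This bound shows that the equality extends to complex arguments. The summand is a bounded continuous function of $\lambda_i$. Apply (b), and subtract the one-point functions for $k+1$ and $k$.
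\end{proof}

\subsection{Proofs of Propositions \ref{curve} and \ref{tacnode}}

\begin{proof}[Proof of Proposition \ref{curve}]
By Lemma \ref{apriori}(a), $\frac1n \mathbb E\Tr$ has a limit $\langle\cdot\rangle$ along a subsequence, and then $E_n$ has a limit $E$. Let
\[ I_0 = \Big\langle \frac{1}{x-M_1}\frac{1}{y-M_2}\Big\rangle, \qquad I_1 = \Big\langle \frac{1}{x-M_1}\frac{W'(y)-W'(M_2)}{y-M_2}\Big\rangle, \]
and let $I_2$ be the limit of the normalized trace in \eqref{En}. We integrate by parts in the entries of $M_2$, with test matrices $(x-M_1)^{-1}$ and $(y-M_2)^{-1}(x-M_1)^{-1}$. We also do so in the entries of $M_1$, with the matrix in $I_1$ as test matrix. Products of traces factorize in the limit by Lemma \ref{apriori}(b), and we obtain
\begin{align*}
\langle (x-M_1)^{-1}W'(M_2)\rangle &= xS_1(x)-1, \\
(X(y)-x)I_0 &= I_1-S_2(y), \\
(Y(x)-y)I_1 &= I_2-1-(W'(y)-x)S_1(x).
\end{align*}
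Eliminating $I_1$ gives, for non-real $x$ and $y$,
\begin{equation} \label{mixed}
E(x,y) = (Y(x)-y)(X(y)-x)(1-I_0(x,y)).
\end{equation}
For large $x$, the $d_2+1$ roots of $E(x,\cdot)$ are therefore $Y(x)$ and the $d_2$ large solutions of $X(y)=x$. This determines $E$. The last $d_2$ roots form one cycle at infinity, and $Y$ is not a polynomial, so $E$ is irreducible.
\end{proof}

Translating $M_1$ and $M_2$ translates $E_n$ and changes $K_n$ by a conjugation. So from now on we assume $x^*=y^*=0$.

\begin{proof}[Proof of Proposition \ref{tacnode}]
By the spectral theorem,
\[ I_0 = \iint \frac{d\mu(\lambda,\lambda')}{(x-\lambda)(y-\lambda')} \]
for a probability measure $\mu$ with marginals $\mu_1,\mu_2$. Stieltjes inversion of \eqref{mixed} in $x$ shows that
\begin{equation} \label{conditional}
y \mapsto \frac{E(x,y)}{(x-X(y))\,(y-Y(x))\,(y-\overline{Y(x)})}
\end{equation}
is the Stieltjes transform of the conditional law $\mu(\cdot \mid \lambda=x)$, for almost every real $x$ near $0$. By continuity it is the Stieltjes transform of a probability measure for every such $x$. It thus maps the upper half-plane into the open lower half-plane.

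By \eqref{sqrt} the Puiseux expansion of $Y$ starts with
\begin{equation} \label{Yexp}
Y(x) \sim a\sqrt x, \qquad a = \pi(c_-+ic_+), \qquad a^{-2} = \kappa(\beta-i).
\end{equation}
By analytic continuation and complex conjugation, $E(x,\cdot)$ has four distinct roots that behave like $\pm a\sqrt x$ and $\pm\bar a\sqrt x$. For small $x>0$ the root $y \sim -\bar a\sqrt x$ lies in the upper half-plane. Since \eqref{conditional} does not vanish there, $X(y)=x$. So the Puiseux expansion of $X$ starts with $\kappa(\beta+i)y^2$.

Let $m \geq 4$ be the order of the zero of $E(0,\cdot)$ at $0$. For $x=0$, the function \eqref{conditional} behaves like a non-zero real multiple of $y^{m-4}/(\beta+i)$. The mapping property forces $m=4$. Hence there are no other roots near $0$, and the four roots form two cycles of length two. Each cycle is an analytic function of $\sqrt x$ with non-zero derivative. Inverting these functions gives $X_\pm$.
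\end{proof}

\subsection{Differential systems} \label{sec:systems}

Regard $f,\widehat f$ as columns and $g,\widehat g$ as rows. We recall from \cite{BEH} that there are real band matrices $Q,P$ with
\[ xf=Qf, \qquad -\hbar f'=Pf, \qquad yg=gP, \qquad -\hbar g'=gQ, \]
and $PQ-QP=\hbar I$. Here $Q_{jk}=0$ unless $-d_2 \leq k-j \leq 1$, and $P_{jk}=0$ unless $-1 \leq k-j \leq d_1$. Furthermore,
\[ Q_{k-1,k}=P_{k,k-1}=\gamma_k := (h_k/h_{k-1})^{1/2}. \]
The matrix $Q-W_n'(P)$ is strictly upper triangular. The matrix $P-V_n'(Q)$ is strictly lower triangular, with $(k,k-1)$ entry $-k\hbar/\gamma_k$.

\begin{lemma} \label{bounded}
At bounded distance from position $(n,n)$, the entries of $P$ and $Q$ are bounded, and those on the outermost diagonals are bounded away from zero.
\end{lemma}

\begin{proof}
Conjugate both matrices so that $Q_{k-1,k}=1$ and $P_{k,k-1}=\gamma_k^2$. By interlacing and Lemma \ref{apriori}(c), $p_{k-1}/p_k$ is the Stieltjes transform of a probability measure on a fixed interval. Expanding $x = \sum_j Q_{kj}p_j/p_k$ at infinity, we see that the entries of $Q$ are bounded. Then so are those of $P$.

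Let $j \geq k>l$. Every term of $Q_{jl} = W_n'(P)_{jl}$ contains the factor $P_{k,k-1}$, so $Q_{jl}=O(\gamma_k^2)$. Every term of $V_n'(Q)_{k,k-1} = \gamma_k^2+k\hbar$ contains such an entry $Q_{jl}$. Hence $k\hbar = O(\gamma_k^2)$. So $\gamma_k$ is bounded above and below, and the conjugation was harmless. The outermost entries are products of the $\gamma_k$ and leading coefficients of $V_n'$, $W_n'$.
\end{proof}

We write the systems of \cite{BEH} in terms of one linear pencil, as in the theory of operator vessels \cite{LKMV}. Let $\Pi$ be the projection onto the indices $k<n$, and let
\[ A=[\Pi,Q], \qquad B=[\Pi,P], \qquad \Gamma=BQ-AP=QB-PA. \]
These matrices vanish outside the rows $n-d_1,\ldots,n+d_2-1$ and the columns $n-d_2,\ldots,n+d_1-1$. We restrict all vectors to these indices. Then $f$, $\widehat g$, $\widehat f$ and $g$, in this order, solve
\begin{align}
-\hbar AF'+(\Gamma-xB)F&=0, & \hbar F'A+F(\Gamma-xB)&=0, \label{xsystem} \\
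-\hbar Bv'+(\Gamma+yA)v&=0, & \hbar u'B+u(\Gamma+yA)&=0. \label{ysystem}
\end{align}

The non-zero rows and columns of $A$ form a square matrix $A_0$ of size $d_2+1$. It is triangular up to a permutation, and has a bounded inverse by Lemma \ref{bounded}. On the other rows, the pencil $yA-xB+\Gamma$ equals $B(Q-x)$. So its block complementary to $A_0$ is triangular, with diagonal entries $P_{j,j+d_1}\gamma_{j+d_1+1}$. The Schur complement therefore has the form $A_0(y-\cA_n(x))$, where $\cA_n$ is a polynomial of bounded degree with bounded coefficients. The same holds for $B$, with Schur complement $-B_0(x-\cB_n(y))$. Thus \eqref{xsystem} and \eqref{ysystem} are equivalent to
\begin{align}
-\hbar F'&=\cA_nF, & \hbar(FA)'&=(FA)\cA_n, \label{xode} \\
\hbar v'&=\cB_nv, & -\hbar(uB)'&=(uB)\cB_n. \label{yode}
\end{align}
Here we keep only the components indexed by the columns of $A_0$, respectively $B_0$. The other components are combinations of these with bounded polynomial coefficients.

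The determinants of $y-\cA_n(x)$ and $x-\cB_n(y)$ are constant multiples of each other. Berg\`ere and Eynard \cite[section 8]{BE} proved that they are constant multiples of $E_n(x,y)$. Along a subsequence, $\cA_n \to \cA$ and $\cB_n \to \cB$.

\subsection{Functions of the second kind} \label{sec:second}

For $\Im z>0$ let
\[ \widetilde g(z) = e^{nV_n(z)}\int \frac{e^{-nV_n(\lambda)}\widehat g(\lambda)}{z-\lambda}\,d\lambda, \]
and define $\widetilde f$ from $\widehat f$ and $W_n$ in the same way. The function $e^{-nV_n}\widehat g_k$ is orthogonal to polynomials of degree less than $k$. It follows that for large $n$, $\widetilde g$ solves the same equation as $\widehat g$. It extends to an entire function, with $\widetilde g-\widetilde g^* = -2\pi i\,\widehat g$. Orthogonality also gives
\begin{equation} \label{green}
|f_k(z)\widetilde g_k(z)| = \left|\int \frac{f_k(\lambda)\widehat g_k(\lambda)}{z-\lambda}\,d\lambda\right| \leq \frac{2k+1}{\Im z},
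\end{equation}
because $f_k\widehat g_k$ is the difference of two one-point functions.

Put $H_n(z,w) = \widetilde g(w)Af(z)$. Its counterpart for $M_2$ is $-g(z)B\widetilde f(w)$. From the definition of $A$ we get
\begin{equation} \label{KH}
(z-w)K_n(z,w) = \widehat g(w)Af(z) = -\frac{H_n(z,w)-\overline{H_n(\bar z,\bar w)}}{2\pi i}.
\end{equation}

\begin{lemma} \label{HB}
We have $H_n(z,z)=1$. For $z,w$ in the upper half-plane, $H_n(z,w) \neq 0$ and $|H_n(\bar z,w)| \leq |H_n(z,w)|$.
\end{lemma}

\begin{proof}
Fix $w$ and let $F(\lambda) = e^{-nV_n(\lambda)}/(w-\lambda)$. By the first identity in \eqref{KH} and the reproducing property of $K_n$,
\[ e^{-nV_n(w)}H_n(z,w) = (w-z)(F-K_nF)(z). \]
This gives $H_n(w,w)=1$. The left-hand side equals $p(z)e^{-nV_n(z)}$ with $\deg p \leq n$, and $F-K_nF$ is orthogonal to $\widehat g_0,\ldots,\widehat g_{n-1}$. These functions form a Chebyshev system, by total positivity of $e^{nxy}$.

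So for every $c \in \mathbb C$, the real polynomial $\Re(c\,p(\lambda)(\bar w-\lambda))$ is zero or has at least $n$ sign changes. Its degree is at most $n+1$, so all its zeros are real. By the Hermite-Kakeya and Hermite-Biehler theorems \cite[section 6.3]{RS}, all zeros of $p(z)(\bar w-z)$ lie in one closed half-plane. It is the lower one, since $\bar w$ is a zero. Both claims follow.
\end{proof}

\subsection{Local reduction}

For sequences of analytic functions near $0$, we write $F_n \approx G_n$ if $|F_n-G_n| = O(e^{-cn})$ on a fixed neighborhood of $0$, for some $c>0$. This relation survives multiplication by functions of size $e^{n(C|z|+o(1))}$. We call $F_n$ \emph{flat} if
\[ \limsup_{n\to\infty} \frac1n \log \max_{|z| \leq r}|F_n(z)| \leq o(r) \qquad \text{as } r \to 0. \]

Let $h(z) = \Re\int_0^z Y$ for $\Im z \geq 0$, and $h(\bar z)=h(z)$. Up to a constant, $h=\Re V-U$. We multiply $f$ by a positive constant, and $\widehat g,\widetilde g$ by its inverse, so that $\frac1n\log|f_k| \to -h$ off the real line. This is possible by Lemma \ref{apriori}(c), and it does not change $H_n$. We normalize $g,\widehat f,\widetilde f$ likewise.

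\begin{lemma} \label{growth}
The functions $f,\widetilde g,g,\widetilde f$ are flat. Locally uniformly for $\Im z \geq 0$,
\[ |f(z)| \leq e^{-nh(z)+o(n)}, \qquad |\widetilde g(z)| \leq e^{nh(z)+o(n)}. \]
The same bounds hold for $g$ and $\widetilde f$, with $\Re\int_0^zX$ in place of $h$.
\end{lemma}

\begin{proof}
For solutions $F$ of \eqref{xode}, the functions $\frac1n\log|F|$ are locally Lipschitz, uniformly in $n$. So pointwise bounds off the real line suffice, and the bound on $\widetilde g$ follows from \eqref{green}. As $\delta \to 0$, the right-hand side in Lemma \ref{apriori}(d) tends to
\[ 2h(x)-2h(z)+\Re V(z)-V(x) = o(|z|), \]
since $Y(0)=0$. Hence $\widehat g$ is flat, and so is $\widetilde g = \widetilde g^*-2\pi i\,\widehat g$. The argument for $g$ and $\widetilde f$ uses $X(0)=0$.
\end{proof}

Let $\mathfrak B$ be the Banach algebra of power series with norm $\sum|c_k|r^k$, for a small $r>0$.

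\begin{lemma} \label{ift}
Let $\cB_n \to \cB$ be polynomial matrices of bounded degree. Let $M(p)$ be a $C^1$ family of matrices over $\mathfrak B$, with $p$ in a Banach space. Suppose that $\cB G=GM(p_0)$, where $G$ is analytic and invertible on $|z| \leq 2r$, and that
\begin{equation} \label{onto}
(N,\delta p) \mapsto [M(p_0),N]-dM(p_0)\delta p
\end{equation}
is surjective. Then there are $G_n \to G$ and $p_n \to p_0$ with
\[ \cB_nG_n-\hbar G_n' \approx G_nM(p_n). \]
\end{lemma}

\begin{proof}
Define $\partial_n \sum c_kz^k = \hbar\sum_{k \leq \epsilon n}kc_kz^{k-1}$. This operator has norm at most $\epsilon/r$, and $\partial_nG \to 0$. The map $(\widetilde G,p) \mapsto \cB\widetilde G-\widetilde GM(p)$ vanishes at $(G,p_0)$ and has a surjective derivative there. We add to it $(\cB_n-\cB-\partial_n)\widetilde G$. For a small fixed $\epsilon$, this term has a small Lipschitz constant, and it tends to zero at $G$. By Graves' theorem \cite{Gr}, the sum has a zero $(G_n,p_n) \to (G,p_0)$. Finally, $\hbar G_n'-\partial_nG_n$ is exponentially small on $|z| \leq r/2$.
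\end{proof}

The proof also works in real subspaces defined by a symmetry under conjugation.

As a first application, choose $G$ such that $G^{-1}\cB G = \diag(\cB^0,\cB^1)$, with $\cB^0(0)$ nilpotent and $\cB^1(0)$ invertible. Let $M(p)$ range over all block diagonal matrices. The two blocks have disjoint spectra, so \eqref{onto} is surjective, and
\begin{equation} \label{split}
\cB_nG_n-\hbar G_n' \approx G_n\diag(\cB_n^0,\cB_n^1).
\end{equation}
The same applies to \eqref{xode}, and so does the next lemma.

\begin{lemma} \label{flat}
Assume \eqref{split}. If $v$ is flat and $\hbar v' \approx \cB_nv$, then $v \approx G_n\binom Z0$, where $Z$ is an exact solution of $\hbar Z'=\cB_n^0Z$. Conversely, if $Z$ is such a solution and $|Z(0)| \leq e^{o(n)}$, then $G_n\binom Z0 \approx v$ for an exact solution $v$. The same holds for row solutions of the adjoint system.
\end{lemma}

\begin{proof}
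By Gronwall's inequality, an approximate solution of size $e^{o(n)}$ at $0$ is $\approx$ to the exact solution with the same value at $0$. It remains to show that a flat solution of $\hbar Z'=\cB_n^1Z$ satisfies $Z \approx 0$. From $Z = \hbar(\cB_n^1)^{-1}Z'$ and Cauchy's estimate,
\[ \max_{|z| \leq \rho}|Z| \leq e^{-1}\max_{|z| \leq \rho+C\hbar}|Z|. \]
Iterating from $\rho=r/2$ up to $r$, we gain a factor of order $e^{-rn/(2C)}$. For small $r$ this beats the bound given by flatness.
\end{proof}

\subsection{Normal form of the system \eqref{yode}}

By Proposition \ref{tacnode}, the block $\cB^0$ has size $2 \times 2$ and eigenvalues $X_\pm$. We first choose $G$ and $\cB^0$ to be real. After a possible swap of coordinates, the eigenvector for $X_+$ is $(1,m)^T$ with $m$ analytic at $0$. Write $m=m_1+im_2$, with $m_1,m_2$ real and analytic.

\begin{lemma} \label{independent}
We have $m_2(0) \neq 0$. Thus the two eigenvectors of $\cB^0$ remain independent at $0$.
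\end{lemma}

\begin{proof}
We work in a small open upper half-disk. Put $u_n = gB/g_n$, $v_n=-g_n\widetilde f$ and $X_n=-\hbar g_n'/g_n$. Then $X_n \to X_+$, $u_nv_n=1$, and
\[ u_n(\cB_n-X_n) = -\hbar u_n', \qquad (\cB_n-X_n)v_n=\hbar v_n'. \]
By interlacing and Lemma \ref{bounded}, $|u_n|$ is locally bounded above and below. So $u_n$ tends to a left eigenvector $u$ of $\cB$. Since $X_+$ is a simple eigenvalue, we have locally $|v_n| \leq C(\hbar|v_n'|+1)$. By \eqref{green}, $v_n=O(n)$. Cauchy's estimate now gives $v_n=O(1)$, and $v_n$ tends to a right eigenvector $v$. Lemma \ref{HB} for $M_2$ and Hurwitz's theorem yield
\begin{equation} \label{HBlimit}
u(z)v(w) \neq 0, \qquad |\overline{u(z)}v(w)| \leq |u(z)v(w)|.
\end{equation}
These properties do not depend on the normalization of the eigenvectors. So we may take $v=G(1,m,0)^T$ and $u=(-m^*,1,0)G^{-1}$.

The function $m_2$ is not identically zero, since $X_+ \neq X_-$. Suppose that $m_2(y) \sim cy^j$ with $c \neq 0$ and $j \geq 1$. Up to terms of order $j+1$,
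\[ u(z)v(w) = F(z,w)+ic(w^j+z^j), \qquad \overline{u(z)}v(w) = F(\bar z,w)+ic(w^j-\bar z^j). \]
Here $F$ is obtained by replacing $m$ with $m_1$. It is real and vanishes on the diagonal.

Let $\Phi$ be the lowest homogeneous part of $u(z)v(w)$. By scaling and Hurwitz's theorem, $\Phi \neq 0$ when both arguments are in the upper half-plane. In particular $\Phi$ does not vanish on the diagonal, so its degree is $j$. Moreover $\Phi(z,1)$ has only real zeros. It is therefore a constant multiple of its imaginary part $c(z^j+1)$. This forces $j=1$ and $\Phi=ic(z+w)$. Then \eqref{HBlimit} gives $|w-\bar z| \leq |w+z|$, which fails for $z=-\bar w$ with $\Re w \neq 0$.
\end{proof}

Define a real analytic function $\phi$ and a real conformal map $\zeta$ near $0$ by
\[ \int_0^yX_\pm = \phi(y) \pm \tfrac{4i}{3}\zeta(y)^3. \]
Then $\phi(y) = \frac13\kappa\beta y^3+O(y^4)$ and $\zeta'(0)^3=\kappa/4$. We consider model matrices
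\begin{equation} \label{modelM}
\mathcal M(\zeta) = -i(4\zeta^2+\nu)\sigma_3+U_1\zeta+U_0, \qquad U_j = \begin{pmatrix} 0&u_j \\ \bar u_j&0\end{pmatrix}, \quad \nu \in \mathbb R.
\end{equation}
With $z=n^{1/3}\zeta$, the $z$-equation in \eqref{FN} becomes $\hbar Z' = \widehat{\mathcal M}Z$. Here $\widehat{\mathcal M}$ has the form \eqref{modelM} with
\begin{equation} \label{hat}
\widehat\nu = n^{-2/3}(s+2q^2), \qquad \widehat u_1=4n^{-1/3}q, \qquad \widehat u_0=2in^{-2/3}q'.
\end{equation}
The following lemma is proved in section \ref{sec:appendix}.

\begin{lemma} \label{rigid}
Let $\mathcal M,\widehat{\mathcal M}$ be two sequences of the form \eqref{modelM} whose parameters tend to zero, with $8\nu-|u_1|^2 = 8\widehat\nu-|\widehat u_1|^2$. Suppose that $\hbar R'=\mathcal MR-R\widehat{\mathcal M}$ and $|R| \leq e^{o(n)}$ on a fixed disk around $0$. Then $R$ is $\approx$ to the diagonal part of $R(0)$.
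\end{lemma}

\begin{proposition} \label{normalform}
There are real analytic functions $\phi_n \to \phi$, $\zeta_n \to \zeta$ with $\phi_n(0)=0$, and real numbers $\widehat s_n=o(n^{2/3})$, such that \eqref{split} holds with bounded $G_n^{\pm1}$ and
\[ \cB_n^0 = \phi_n'I+\zeta_n'\,\widehat{\mathcal M}(\zeta_n). \]
Here $\widehat{\mathcal M}$ is given by \eqref{hat} with $s=\widehat s_n$.
\end{proposition}

\begin{proof}
\emph{Step 1: reduction to \eqref{modelM}.} By Lemma \ref{independent} we can take the conjugate eigenvectors $v^*,v$ as the first two columns of $G$. Then $\cB^0 = \phi'I-4i\zeta^2\zeta'\sigma_3$. We apply Lemma \ref{ift} to the family
\[ \diag\left(\phi'I+\zeta'\mathcal M(\zeta),\, \cB^1\right), \]
preserving the symmetry $G^*=G\diag(\sigma_1,I)$. The parameters are the real functions $\phi',\zeta',\cB^1$ over $\mathfrak B$ and the numbers $\zeta(0),\nu,u_0,u_1$.

Surjectivity of \eqref{onto} has to be checked only in the upper left block. The variation of $\phi'$ gives the scalar part. The commutator gives all off-diagonal entries that are divisible by $y^2$, and $u_0,u_1$ give the remainders. The $\sigma_3$ part is $-i\big((4\zeta^2\delta\zeta)'+\zeta'\delta\nu\big)$. To make the bracket equal to a given real $F$, choose $\delta\nu=F(0)/\zeta'(0)$ and $\delta\zeta = (4\zeta^2)^{-1}\int_0^y(F-\zeta'\delta\nu)$.

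Thus \eqref{split} holds with $\cB_n^0=\phi_n'I+\zeta_n'\mathcal M(\zeta_n)$, where the parameters of $\mathcal M$ tend to zero.

\emph{Step 2: two special solutions.} By Lemmas \ref{growth} and \ref{flat} there are solutions $Z_0,Z_+$ of $\hbar Z'=\mathcal MZ$ with
\[ -gB \approx e^{-n\phi_n}\big(\det(Z_0(\zeta_n),\cdot),\,0\big)G_n^{-1}, \qquad \widetilde f \approx e^{n\phi_n}G_n\binom{Z_+(\zeta_n)}{0}. \]
On a small closed upper half-disk, Lemma \ref{growth} gives
\begin{equation} \label{Zbound}
|Z_0(\zeta)| \leq e^{o(n)}|e^{-4in\zeta^3/3}|, \qquad |Z_+(\zeta)| \leq e^{o(n)}|e^{4in\zeta^3/3}|.
\end{equation}
Since $g$ is real and $-gB\widetilde f=1$, we can multiply $Z_0,Z_+$ by constants of modulus $1+o(1)$ so that
\[ \sigma_1Z_0^*=Z_0, \qquad \det(Z_0,Z_+)=1. \]
Then $Z_-=\sigma_1Z_+^*$ is a solution with $\det(Z_0,Z_-)=-1$. Hence
\[ Z_++Z_-=\lambda Z_0, \qquad \lambda = \det(Z_-,Z_+) \in \mathbb R, \qquad |\lambda| \leq e^{o(n)}. \]

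We claim that $|\lambda| \geq e^{-o(n)}$. Otherwise $Z_+ \approx -Z_-$ along a subsequence. Near a small point $\zeta_0>0$, \eqref{Zbound} then gives
\[ \tfrac1n\log|Z_+| \leq -\tfrac43|\Im\zeta^3|+o(1) \]
on both sides of the real line. By subharmonicity $Z_+(\zeta_0)$ is exponentially small. This contradicts $\det(Z_0,Z_+)=1$ and \eqref{Zbound}.

\emph{Step 3: comparison with the Hastings-McLeod solution.} Put $\widehat s_n = \frac18n^{2/3}(8\nu-|u_1|^2)$. For $s=\widehat s_n$ the parameters \eqref{hat} tend to zero, and $8\widehat\nu-|\widehat u_1|^2 = 8\nu-|u_1|^2$. Let
\[ \widehat Z_0(\zeta) = \psi^{(0)}(n^{1/3}\zeta;\widehat s_n), \qquad \widehat Z_+(\zeta) = \psi^{(2)}(n^{1/3}\zeta;\widehat s_n). \]
These also satisfy \eqref{Zbound}. Indeed, this is \eqref{psibound} for $s=0$, and integrating the $s$-equation in \eqref{FN} up to $\widehat s_n=o(n^{2/3})$ costs a factor $e^{o(n)}$. The matrix
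\[ R = \lambda Z_0\det(\cdot,\widehat Z_+)+Z_+\det(\widehat Z_0,\cdot) \]
maps $\widehat Z_+$ to $Z_+$ and $\sigma_1\widehat Z_+^* = \widehat Z_0-\widehat Z_+$ to $Z_-$. Therefore
\[ \hbar R'=\mathcal MR-R\widehat{\mathcal M}, \qquad \det R=\lambda, \qquad R^*=\sigma_1R\sigma_1. \]
By \eqref{Zbound}, $|R| \leq e^{o(n)}$ on the upper half-disk, and by symmetry on the whole disk. Lemma \ref{rigid} and the lower bound on $|\lambda|$ give $|\lambda|^{-1/2}R \approx \Delta$, with $\Delta$ a constant diagonal unitary matrix. Hence $\mathcal M \approx \Delta\widehat{\mathcal M}\Delta^{-1}$, and we absorb $\Delta$ in $G_n$.
\end{proof}

We now compare $\widehat s_n$ with $s_n$. Let $b_n=8n^{-2/3}\widehat s_n \to 0$. Then
\[ \det\widehat{\mathcal M} = 16\zeta^4+b_n\zeta^2+O(b_n^2+\hbar). \]
By \eqref{split}, $\cB_n$ is conjugate to $\diag(\cB_n^0,\cB_n^1)+O(\hbar)$. Power sums of a cluster of zeros are contour integrals, so they depend on the function in a Lipschitz way. It follows that
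\begin{equation} \label{TDnormal}
T_n=\phi_n'+O(\hbar), \qquad D_n = \zeta_n'^2\,(16\zeta_n^4+b_n\zeta_n^2)+O(b_n^2+\hbar).
\end{equation}
For the same reason,
\begin{equation} \label{powersums}
\begin{aligned}
\zeta_n(y_n) &= O(|b_n|+\hbar), \\
\sum_j(y_{n,j}-y_n)^2 &= -\frac{b_n(1+o(1))}{8\zeta'(0)^2}+O(\hbar).
\end{aligned}
\end{equation}
Since $\varepsilon_n\zeta'(0) \sim n^{-1/3}$, this means that $s_n=\widehat s_n(1+o(1))+o(1)$.

\subsection{Proof of Theorem \ref{main}}

The potentials may depend on $n$, so we can translate once more and assume $x_n=y_n=0$. The resulting conjugation of $K_n$ is the exponential prefactor in \eqref{limit}. By \eqref{TDnormal} and \eqref{powersums}, locally uniformly in $z$,
\begin{equation} \label{scaling}
\widehat s_n \to s, \qquad n^{1/3}\zeta_n(\varepsilon_nz) \to z, \qquad n\phi_n(\varepsilon_nz) \to \theta(z).
\end{equation}

By Proposition \ref{normalform} and Lemma \ref{flat} there are exact solutions $v,u$ of \eqref{ysystem} with
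\begin{equation} \label{uv}
v \approx e^{n\phi_n}G_n\binom{\widehat Z_0(\zeta_n)}{0}, \qquad uB \approx e^{-n\phi_n}\big(\det(\cdot,\widehat Z_+(\zeta_n)),\,0\big)G_n^{-1}.
\end{equation}
Near $0$, \eqref{Zbound} gives $|v(y)| \leq e^{-cn|y|^3+o(n)}$ on the imaginary axis, and
\begin{equation} \label{ubound}
\tfrac1n\log|u(y)| \leq -\Re\frac{y^3}{3a^2}+O(|y|^4)+o(1), \qquad \Im y \geq 0.
\end{equation}
Here $a$ is as in \eqref{Yexp}, so that $\arg a=\omega/2$. For a small fixed $r>0$, let $\Sigma_r = \Sigma \cap \{|y| \leq r\}$ and
\[ F_1(x) = \int_{-ir}^{ir}e^{-nxy}v(y)\,dy, \qquad F_2(x) = \int_{\Sigma_r}e^{nxy}u(y)\,dy. \]
Both functions are bounded by $e^{Cn|x|^{3/2}+o(n)}$, so they are flat.

\begin{lemma} \label{laplace}
There are constants $c_n,c_n'$ of size at most $e^{o(n)}$ such that
\[ f \approx c_nF_1, \qquad F_2A \approx c_n'\,\widetilde gA. \]
\end{lemma}

\begin{proof}
By \eqref{Yexp} we have $h(x) \geq c|x|^{3/2}$ on some interval $[-r',r']$. Put
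\[ \check f(y) = \int_{-r'}^{r'}e^{nxy}f(x)\,dx. \]
By Lemma \ref{growth} this function is flat, and it is bounded by $e^{o(n)}$ on the imaginary axis. Integration by parts shows that it solves the first equation in \eqref{ysystem}, up to boundary terms that are $\approx 0$. By Lemma \ref{flat},
\[ \check f \approx e^{n\phi_n}G_n\binom{Z(\zeta_n)}{0}, \]
where $Z$ is a combination of $\widehat Z_0$ and $\widehat Z_+$. The coefficient of $\widehat Z_+$ is $\det(\widehat Z_0,Z)$. Evaluating it at a small imaginary $y$, we see that it is exponentially small. So $\check f$ is $\approx$ to a multiple of $v$. We take $r$ so small that this holds on $|y| \leq r$.

Next we invert the transform:
\[ \frac{n}{2\pi i}\int_{-ir}^{ir}e^{-nxy}\check f(y)\,dy = \frac1{2\pi i}\int_{-r'}^{r'}f(\lambda)\,\frac{e^{inr(\lambda-x)}-e^{-inr(\lambda-x)}}{\lambda-x}\,d\lambda. \]
Since $Y(0)=0$, the function $h(\lambda)+r|\Im\lambda|$ is positive on the boundary of a sufficiently thin rectangle $|\Re\lambda| \leq r'$, $|\Im\lambda| \leq \delta$. We move the first term to the upper half of this boundary and the second term to the lower half. This produces the residue $f(x)$, and the remaining integrals are $\approx 0$. Hence $f \approx c_nF_1$.

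Integration by parts also shows that $F_2$ solves the second equation in \eqref{xsystem}, up to terms that are $\approx 0$. Take $x$ on the ray $\arg x=(2\pi-\omega)/3$, where $ax^{3/2}<0$. Translate $\Sigma_r$ by $a\sqrt x$. The new contour stays in the upper half-plane, and the connecting segments at its ends contribute $O(e^{-cn})$. On it we have $y=a\sqrt x(1+\rho e^{\pm i\pi/3})$ with $\rho \geq 0$, and
\[ \Re\Big(xy-\frac{y^3}{3a^2}\Big) = -|a||x|^{3/2}\Big(\frac23+\frac{\rho^2}2+\frac{\rho^3}3\Big). \]
So by \eqref{ubound},
\begin{equation} \label{recessive}
\limsup_{n\to\infty}\tfrac1n\log|F_2(x)| \leq -\tfrac23|a||x|^{3/2}(1+o(1)) \qquad \text{as } x \to 0.
\end{equation}
By Lemma \ref{growth}, $\widetilde g$ satisfies the same bound.

By Lemma \ref{flat}, $F_2A$ and $\widetilde gA$ correspond to two exact row solutions $Z_1,Z_2$ of the $4 \times 4$ block of \eqref{xode}. The limiting eigenvalues of this block behave like $\pm a\sqrt x$ and $\pm\bar a\sqrt x$. The wedge product $Z_1\wedge Z_2$ solves a linear system whose eigenvalues are sums of two different ones of these. Up to a factor $e^{o(n)}$, a solution cannot decay faster along the ray than the least exponent allows; this follows by freezing the coefficients on short intervals. Thus
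\[ |Z_1\wedge Z_2(0)| \leq |Z_1\wedge Z_2(x)|\exp\Big(\tfrac23n|a||x|^{3/2}\big(1+|\cos\omega|+o(1)\big)+o(n)\Big), \]
where $o(1)$ refers to $x \to 0$. Since $1+|\cos\omega|<2$, \eqref{recessive} shows that $Z_1\wedge Z_2(0)$ is exponentially small. Hence $F_2A\wedge\widetilde gA \approx 0$. We contract with $f$ and use $\widetilde gAf=1$. This gives the claim, with $c_n'=F_2(0)Af(0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $N_n(x,x')=F_2(x')AF_1(x)$. By Lemma \ref{laplace}, $c_nN_n \approx c_n'H_n$. Also $1 \approx c_n\widetilde gAF_1$, so that $|c_n| \geq e^{-o(n)}$. Since $H_n(0,0)=1$, we obtain
\begin{equation} \label{NH}
N_n(x,x') \approx N_n(0,0)H_n(x,x').
\end{equation}

Put $k_n(z,w)=u(\varepsilon_nw)Bv(\varepsilon_nz)$. The two equations \eqref{ysystem} give
\[ (y-y')\,u(y')Av(y) = \hbar(\partial_y+\partial_{y'})\,u(y')Bv(y). \]
Therefore
\begin{equation} \label{Nn}
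nN_n\Big(\frac{\xi}{n\varepsilon_n},\frac{\eta}{n\varepsilon_n}\Big) = \iint e^{\eta w-\xi z}\,\frac{(\partial_z+\partial_w)k_n(z,w)}{z-w}\,dz\,dw,
\end{equation}
where $z \in i\mathbb R$, $w \in \Sigma$ and $|z|,|w| \leq r/\varepsilon_n$.

We have $G_n(y')^{-1}G_n(y)=I+O(y-y')$. So $k_n \to k$ locally uniformly, by \eqref{scaling} and \eqref{uv}. For $|z| \leq 2r/\varepsilon_n$, Taylor expansion shows that $n\phi_n(\varepsilon_nz)-\theta(z)$ and $n\zeta_n(\varepsilon_nz)^3-z^3$ are bounded by $(Cr+o(1))(1+|z|^3)$. If $r$ is small, \eqref{psibound} then gives
\[ |k_n(z,w)| \leq Ce^{-c|z|^3-c|w|^3} \]
within any fixed distance of the contours. The quotient in \eqref{Nn} is analytic. By Cauchy's estimates and the maximum principle, it converges and satisfies a bound of the same type. Hence \eqref{Nn} tends to $2\pi iH(\xi,\eta)$, locally uniformly on $\mathbb C^2$, where
\begin{equation} \label{H}
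H(\xi,\eta) = \frac1{2\pi i}\int_{-i\infty}^{i\infty}dz\int_\Sigma dw\;e^{\eta w-\xi z}\,\frac{(\partial_z+\partial_w)k(z,w)}{z-w}.
\end{equation}

Let $l(z,w)=e^{\eta w-\xi z}k(z,w)$ and $J(w)=\int_{i\mathbb R}l(z,w)(z-w)^{-1}dz$. Off the imaginary axis, integration by parts gives
\[ J'(w)=\int_{i\mathbb R}\frac{(\partial_z+\partial_w)l(z,w)}{z-w}\,dz. \]
The integral of $J'$ over $\Sigma$ equals the jump of $J$ at $0$, which is $2\pi i\,l(0,0)=2\pi i$. Thus
\begin{equation} \label{H2}
H(\xi,\eta) = 1+\frac{\xi-\eta}{2\pi i}\iint e^{\eta w-\xi z}\,\frac{k(z,w)}{z-w}\,dz\,dw.
\end{equation}
In particular $nN_n(0,0) \to 2\pi i$. By \eqref{NH}, the rescaled $H_n$ tends to $H$, locally uniformly on $\mathbb C^2$. By \eqref{KH}, the limit in \eqref{limit} exists, also on the diagonal, and it equals
\begin{equation} \label{KfromH}
-\frac{\Im H(\xi,\eta)}{\pi(\xi-\eta)} = \mathbb K(\xi,\eta;s,t,\beta).
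\end{equation}
The last equality follows from \eqref{H2}.
\end{proof}

\section{The kernel and its parameters} \label{sec:complements}

\subsection{Proof of Proposition \ref{DG}}

We use the solutions $m^{(j)}(z;\tau)$ of the $4 \times 4$ system of \cite{K}, with $r_1=r_2=1$ and $s_1=s_2=\sigma$, and we put $\widetilde m=m^{(1)}-m^{(2)}$. By \cite[section 4.2]{K},
\[ K^{crit}(x,y) = \frac{H^{(0)}+H^{(3)}}{2\pi i(x-y)}, \qquad H^{(j)} = \widetilde m(ix;-\tau)^T\begin{pmatrix}O&I\\-I&O\end{pmatrix}m^{(j)}(iy;\tau), \]
and $H^{(0)}=1$, $H^{(3)}=-1$ for $x=y$. Put $\xi=-2^{2/3}x$ and $\eta=-2^{2/3}y$.

The transform $\psi \mapsto \int e^{\eta w-tw^2/2}\psi(w)\,dw$ turns the $z$-equation in \eqref{FN} into the equation for the first two components of $m(iy;\tau)$. This is shown in \cite{LW}, and it can be checked by integrating by parts in \cite[Lemma 3.1]{K}. The integral of $\psi^{(2)}$ over $\Sigma$ is recessive as $iy \to +\infty$, by the contour shift that led to \eqref{recessive}. So it corresponds to a multiple of $m^{(0)}$. In the same way, the integral of $\psi^{(1)}$ over $\overline\Sigma$ corresponds to a multiple of $m^{(3)}$.

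The solution $\widetilde m$ decays like $e^{-c|x|^{3/2}}$ in both directions of the imaginary axis. Its Fourier transform thus gives a solution of \eqref{FN} of size $e^{O(|z|^2)}$ on $i\mathbb R$, which must be a multiple of $\psi^{(0)}$. So the first two components of $\widetilde m(ix;-\tau)$ are a multiple of $\int_{i\mathbb R}e^{-\xi z+tz^2/2}\sigma_1\psi^{(0)}(z)\,dz$.

Let $\mathbf a,\mathbf b$ be the first two components of $\widetilde m(\cdot;-\tau)$ and $m^{(j)}(\cdot;\tau)$. The formulas for the other two components in \cite[section 2.2]{K} give
\[ iH^{(j)} = \mathbf a^T\mathbf b'-\mathbf a'^T\mathbf b-2\tau\,\mathbf a^T\sigma_3\mathbf b-2^{2/3}q\det(\mathbf a,\mathbf b). \]
Inserting the integrals, we find that $H^{(0)}$ is a constant times the double integral of
\[ e^{\eta w-\xi z+t(z^2-w^2)/2}\det\Big(\psi^{(0)}(z),\big(t+4i(z+w)\sigma_3-4q\sigma_1\big)\psi^{(2)}(w)\Big). \]
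By \eqref{FN} this is the integrand in \eqref{H} for $\beta=0$. Comparing values on the diagonal gives $H^{(0)}=H$, and likewise $H^{(3)}=-\overline H$. Now use \eqref{KfromH}. \qed

\subsection{Proof of Theorem \ref{existence}}

Consider the square $|\alpha+\tau| \leq r$, $|\alpha-\tau+2| \leq r$, with $r$ small. Let $T,D$ be defined from $E$ near the origin as in \eqref{TD}, and let $y_1,\ldots,y_4$ be the small zeros of $D$.

First let $\delta=0$. Then $M_2$ is the one-matrix model with potential $\frac14y^4+\frac12(\alpha-\tau)y^2$, and $T=\frac12(y^3+(\alpha+\tau)y)$. The equilibrium measure is explicit \cite{BI}. It gives
\[ 4D = \begin{cases}(y^2+c)^2(b^2-y^2), & \alpha-\tau>-2, \\ y^2(y^2-c)(b^2-y^2), & \alpha-\tau<-2,\end{cases} \]
with $c>0$, where $c \to 0$ and $b \to 2$ as $\alpha-\tau \to -2$. At the center of the square, $E=-(x^2-xy^3+y^4)$. We see that $T'(0)$ has opposite signs on one pair of opposite sides of the square, and $\sum y_j^2$ has opposite signs on the other pair.

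The constant $R$ in Lemma \ref{apriori} is uniform on the square for small $\delta \geq 0$. The rate function depends continuously on the potentials, and hence so do $\mu_1,\mu_2$. The argument that determined $E$ in Proposition \ref{curve} now shows that $E$ is continuous in $(\alpha,\tau,\delta)$, also at $\delta=0$. So the signs persist for small $\delta$, which we now fix.

By Proposition \ref{curve}, $E_n \to E$ uniformly on the square. By parity $T_n$ is odd and $D_n$ is even, so $x_n=y_n=0$. The continuous functions $s_n$ and $t_n$ of $(\alpha,\tau)$ tend to $+\infty$ and $-\infty$ on the respective opposite sides. By the Poincar\'e-Miranda theorem, for large $n$ there is a point $(\alpha_n,\tau_n)$ at which $(s_n,t_n)=(s,t)$.

At an accumulation point we have $T'(0)=0$ and $\sum y_j^2=0$. At the center of the square with $\delta=0$, the functions $X$ and $Y$ are small near $0$. By continuity, and since the small roots are separated from the others, $X(y)$ is still one of the two small roots of $E(\cdot,y)$ on an upper half-disk. Likewise $Y(x)$ is one of the four small roots of $E(x,\cdot)$.

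In particular, the non-real zeros of $D=-(X-T)^2$ near $0$ have even order. By parity they could only be two double zeros on the imaginary axis, and this contradicts $\sum y_j^2=0$. So the $y_j$ are real, and therefore they all vanish. The two branches of the curve are then $x=\pm i\kappa y^2+O(y^3)$ with $\kappa>0$. Hence \eqref{sqrt} holds at $0$ with $c_+=c_-$. We conclude by applying Theorem \ref{main} along convergent subsequences. \qed

\subsection{Proof of Proposition \ref{rate}}

Let $\delta_n=\|E_n-E\|$, and suppose that the estimate fails. Along a subsequence, $\hbar=o(\delta_n)$ and $(E_n-E)/\delta_n \to \dot E \neq 0$. By \eqref{En}, $\dot E$ has degree less than $d_1$ in $x$ and less than $d_2$ in $y$, and it has no term $x^{d_1-1}y^{d_2-1}$. We show that
\[ \Omega = \frac{\dot E\,dx}{\partial_yE} = -\frac{\dot E\,dy}{\partial_xE} \]
is holomorphic on the Riemann surface of $E$. In genus zero this gives $\Omega=0$. Then $E$ divides $\dot E$, which is impossible.

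On the branch $y=Y(x)$ at infinity, $\partial_yE$ is of exact order $x^{d_1d_2}$ and $\dot E=O(x^{d_1d_2-2})$. So $\Omega$ is regular there. By symmetry it is regular at the other point at infinity.

Let $(x_0,Y(x_0))$ be a visible node. Along a subsequence, some small circle around $x_0$ stays away from the zeros of $p_{n-d_2},\ldots,p_n$. By interlacing, the vector $f/f_n$ in \eqref{xode} is bounded near this circle. So $Y_n=-\hbar f_n'/f_n$ satisfies $E_n(x,Y_n(x))=O(\hbar)$ on it, and
\[ \frac{Y_n-Y}{\delta_n} \to -\frac{\dot E}{\partial_yE}(x,Y(x)). \]
On the circle, $Y_n$ differs by $O(\hbar)$ from a function that is analytic inside. So the limit is analytic at $x_0$. Hence $\dot E$ vanishes at the node, and $\Omega$ is regular on both branches. Nodes $(X(y_0),y_0)$ are treated in the same way.

Finally consider $(x^*,y^*)=(0,0)$. The numbers $T_n(0)$, $T_n'(0)$, $y_n$ and $\sum(y_{n,j}-y_n)^2$ are $O(\delta_n)$. By \eqref{powersums}, so are $b_n$ and $\zeta_n(0)$. By \eqref{TDnormal}, $D_n(0)$ and $D_n'(0)$ are $O(\delta_n^2+\hbar)$, and then so are $E_n(0,0)$ and $\partial_yE_n(0,0)$. Thus $\dot E=O(y^2)$ on both branches $x=X_\pm(y)$. On these branches $\partial_xE$ has exact order $y^2$, so $\Omega$ is regular here as well.

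This proves the estimate. For fixed potentials it gives $x_n-x^*=O(\hbar)$, $y_n-y^*=O(\hbar)$ and $s_n,t_n \to 0$, and Theorem \ref{main} applies. \qed

\section{Appendix: Proof of Lemma \ref{rigid}} \label{sec:appendix}

Let $\delta=\delta_n \to 0$ bound all parameters, and let $r<1$ be the radius of the disk. Write $R=\sum R_k\zeta^k$ and $R_k=\mathsf D_k+\mathsf O_k$, with $\mathsf D_k$ diagonal and $\mathsf O_k$ off-diagonal. Put $R_k=0$ for $k<0$, and $\Lambda_jN=U_jN-N\widehat U_j$. The differential equation gives, for all integers $k$,
\begin{align}
8i\sigma_3\mathsf O_k &= \Lambda_1\mathsf D_{k+1}+\Lambda_0\mathsf D_{k+2}-i(\nu+\widehat\nu)\sigma_3\mathsf O_{k+2}-\hbar(k+3)\mathsf O_{k+3}, \label{recO} \\
\hbar k\,\mathsf D_k &= -i(\nu-\widehat\nu)\sigma_3\mathsf D_{k-1}+\Lambda_1\mathsf O_{k-2}+\Lambda_0\mathsf O_{k-1}. \label{recD}
\end{align}
The $U_j$ anticommute with $\sigma_3$. For diagonal $\mathsf D$ this gives
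\begin{align*}
\Lambda_1(\sigma_3\Lambda_1\mathsf D) &= -\big(|u_1|^2-|\widehat u_1|^2\big)\sigma_3\mathsf D, \\
\Lambda_1(\sigma_3\Lambda_0\mathsf D)+\Lambda_0(\sigma_3\Lambda_1\mathsf D) &= -2\Re\big(u_1\bar u_0-\widehat u_1\overline{\widehat u_0}\big)\sigma_3\mathsf D.
\end{align*}
We insert \eqref{recO} for $\mathsf O_{k-2}$ and $\mathsf O_{k-1}$ in \eqref{recD}. The terms with $\mathsf D_{k-1}$ cancel, because $8\nu-|u_1|^2=8\widehat\nu-|\widehat u_1|^2$. For $1 \leq k \leq n$ we are left with
\[ (\hbar k-ib\sigma_3)\mathsf D_k = O(\delta)\big(|\mathsf D_{k+1}|+|\mathsf O_k|+|\mathsf O_{k+1}|+|\mathsf O_{k+2}|\big), \]
where $b$ is real. The inverse of $\hbar k-ib\sigma_3$ therefore has norm at most $n/k$. Together with \eqref{recO} this yields
\begin{equation} \label{step}
|R_k| \leq C\Big(\frac{\delta n}{k}+\frac kn\Big)\max_{k<j\leq k+3}|R_j|, \qquad 1 \leq k \leq n.
\end{equation}

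Choose $\epsilon>0$ with $(2C\epsilon)^{1/6} \leq r/e$. Start from $1 \leq k \leq \epsilon n/2$, and iterate \eqref{step} until the index exceeds $\epsilon n$. At least $\epsilon n/6-1$ steps use an index of at least $\epsilon n/2$. For large $n$, each of them contributes a factor of at most $2C\epsilon$. The product of the other factors is at most
\[ \prod_{j\geq1}\max(1,2C\delta n/j) \leq e^{2C\delta n}=e^{o(n)}. \]
By Cauchy's estimate the last coefficient is at most $e^{o(n)}r^{-\epsilon n-3}$. Hence $|R_k| \leq e^{-\epsilon n+o(n)}$ for $1 \leq k \leq \epsilon n/2$. The terms with $k>\epsilon n/2$ have an exponentially small sum on $|\zeta| \leq r/2$. So $R \approx R_0$, and $\mathsf O_0$ is exponentially small by \eqref{recO}. \qed

\end{document}
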